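\documentclass{article}
\usepackage{amsmath,amssymb,amsthm,geometry}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{definition}[theorem]{Definition}
\newtheorem{assumption}[theorem]{Assumption}
\newtheorem{remark}[theorem]{Remark}
\numberwithin{equation}{section}
\newcommand{\E}{\mathbb E}
\newcommand{\R}{\mathbb R}
\newcommand{\T}{\mathbb T}
\newcommand{\W}{\mathrm W}
\newcommand{\dd}{\,\mathrm d}
\DeclareMathOperator{\tr}{tr}

\title{Master Equations with Common Noise:\\ The Sharp Threshold for Uniqueness of Weak Solutions}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
In this manuscript, we determine how far beyond the Lipschitz class the master equation for mean field games (of controls) retains uniqueness when no monotonicity is assumed. For Lipschitz data the exact threshold is Osgood's condition. A weak solution with an Osgood modulus of continuity is the only weak solution, while for every other modulus there are data with two solutions having that modulus. Smoothness of the data does not repair this. For any positive common noise and any idiosyncratic noise, we construct smooth data with a continuum of solutions that are H\"older continuous with every exponent below one. Each is the value of an equilibrium, and each is a limit of global classical solutions whose data converge smoothly. Hence no notion of weak solution can contain the classical solutions and be both stable and unique.
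\end{abstract}

\noindent\textbf{MSC codes.} 35Q89, 49N80, 35A02, 60H30, 91A16.

\section{Introduction}
\subsection{Background}
Mean field games (MFG) go back to Lasry--Lions \cite{LL} and Huang--Malham\'e--Caines \cite{HMC}. In a mean field game of controls (MFGC), the costs may also depend on the law of the controls. The value of such a game formally solves the master equation
\begin{equation}\label{master}
\begin{gathered}
\partial_tV+\frac{\widehat\sigma^2}{2}\tr(\partial_{xx}V)+H(t,x,\partial_xV,\rho)+\mathcal MV=0,\qquad V(T,x,\mu)=G(x,\mu),\\
\mathcal MV:=\bar{\widetilde\E}\Big[\tr\Big(\frac{\widehat\sigma^2}{2}\partial_{\tilde x\mu}V+\sigma_0^2\partial_{x\mu}V+\frac{\sigma_0^2}{2}\partial_{\mu\mu}V\Big)+\partial_\mu V\cdot\partial_pH\big(t,\tilde\xi,\partial_xV(t,\tilde\xi,\mu),\rho\big)\Big],\\
\rho=\big(id,\partial_pH(t,\cdot,\partial_xV(t,\cdot,\mu),\rho)\big)\#\mu .
\end{gathered}
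\end{equation}
Here $\sigma,\sigma_0\ge0$ are the intensities of the idiosyncratic and common noises, and $\widehat\sigma^2=\sigma^2+\sigma_0^2$. The Lions derivatives are evaluated at independent variables $\tilde\xi,\bar\xi$ with law $\mu$.

Under monotonicity conditions, global classical solutions were obtained in \cite{CDLL,GMMZ} for MFG and in \cite{JM,LLMS} for MFGC. Several weaker notions are available: the good, weak and weak viscosity solutions of Mou--Zhang \cite{MZ}, the Lipschitz solutions of Bertucci--Lasry--Lions \cite{BLL}, and the monotone solutions of \cite{Ber,CS,Mey}. Li--Liu--Mou--Wu \cite{LLMW} recently carried these notions over to MFGC and proved their equivalence, under suitable assumptions, for solutions with Lipschitz $\partial_xV$.

\subsection{Motivations}
In \cite{MZ,LLMW}, monotonicity is used to keep $\partial_xV$ Lipschitz continuous. Uniqueness within the Lipschitz class does not need it \cite{MZ,BLL}. Without monotonicity the Lipschitz constant can blow up, and the general theory stops at that time. As stressed in \cite{BLL}, no general notion of weak solution is known. Theories that go further use extra structure, such as a potential \cite{CD} or a scalar conservation law \cite{GM}.

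This leaves two questions. What regularity of a weak solution guarantees its uniqueness? And is there any notion of solution beyond the blow-up time that is both unique and stable? The familiar examples with several equilibria \cite{BF,DF} do not settle them. Multiplicity of equilibria is compatible with a well-posed selection, as entropy solutions show.

\subsection{Our contributions}
\subsubsection{The Osgood threshold}
We answer the first question for Lipschitz data. If a weak solution $U=\partial_xV$ has a modulus of continuity $\omega$ with $\int_0^1\dd r/\omega(r)=\infty$, then there is no other weak solution (Theorem \ref{thm:osgood}). Conversely, for every concave $\omega$ violating this condition, we construct data satisfying the regularity, growth and convexity assumptions of \cite{LLMW}, together with two weak solutions of modulus $C\omega$ (Theorem \ref{thm:lip}). For instance, the modulus $r\log(1/r)$ guarantees uniqueness, and $r\log^{1+\varepsilon}(1/r)$ does not.

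\subsubsection{Non-uniqueness for smooth data}
Our main result, Theorem \ref{thm:smooth}, answers the second question negatively. For all $\sigma\ge0$, $\sigma_0>0$, $T>0$ and $d\ge6$, there is an MFG with smooth data and a uniformly concave Hamiltonian whose master equation has a continuum of weak solutions. These solutions have no shocks: they are $\alpha$-H\"older continuous for every $\alpha<1$. Each generates an equilibrium from every initial condition. Each is also a limit of global classical solutions for Hamiltonians that converge with all their derivatives. Thus any admissibility criterion that accepts classical solutions and passes to limits accepts all of them (Corollary \ref{cor}).

\subsubsection{The method}
Both counterexamples come from a degenerate parabolic system with two unknowns, which we lift to the Wasserstein space. For smooth data there are two stages. First, rare excursions of the common noise steepen the solution. The first moment of the resulting stretching factor diverges while all lower moments stay finite, so only Lipschitz continuity is lost. Second, the resulting profile is unstable at all small scales, and a perturbation emerges from scale zero.

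Deriving non-uniqueness from instability is an idea from fluid mechanics \cite{JS,Vis,ABC}, and scale-by-scale constructions of blow-up appear in \cite{CM}. The failure of selection by approximation parallels Nadirashvili's theorem \cite{Nad} for elliptic equations with measurable coefficients. Sharpness of Osgood's condition is known for linear transport with a prescribed rough drift \cite{CK,LLT}. Here the data are regular and the equation produces the roughness itself. Non-unique continuous solutions of certain hyperbolic systems were found in \cite{CVY}. Our proofs do not rely on these results.

\subsection*{Organization}
Section 2 defines weak solutions and explains the lifting. Section 3 proves uniqueness under Osgood's condition, and Section 4 proves that the condition is necessary. Section 5 treats smooth data.

\section{Preliminaries}
\subsection{The notion of weak solution}
We use the probabilistic setting of \cite{LLMW}. The idiosyncratic and common noises are independent Brownian motions $B,B^0$ in $\R^d$, and $\mathcal L^0$ is the conditional law given $B^0$. We write $M_1(\mu)=\int|x|\dd\mu$ and $\Theta=[0,T]\times\R^d\times\mathcal P_2(\R^d)$. The Hamiltonian is $H=\inf_a\{p\cdot a+L(t,x,a,\rho)\}$, and it may depend on time. For $\nu=\mathcal L(X,Y)$, the equation $\rho=\mathcal L(X,\partial_pH(t,X,Y,\rho))$ is assumed to have a unique solution $\Phi_t(\nu)$. We put $\widehat H(t,x,p,\nu)=H(t,x,p,\Phi_t(\nu))$.

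\begin{assumption}\label{ass}
$\partial_xG$, $\partial_x\widehat H$ and $\partial_p\widehat H$ are continuous. They are Lipschitz continuous in $x$, $p$ and the measure, under $\W_1$, uniformly in $t$.
\end{assumption}

\begin{definition}\label{def}
Let $U:\Theta\to\R^d$ be continuous and a gradient in $x$, with $U(T)=\partial_xG$ and $|U|\le C(1+|x|+M_1(\mu))$. We call $U$ a weak solution of \eqref{master} if the following holds for every $t_0$, every $x$ and every square integrable $\xi$ independent of the noises. The equation
\begin{equation}\label{flow}
\begin{gathered}
\dd X_t=\partial_p\widehat H(t,X_t,U(t,X_t,\mu_t),\nu_t)\dd t+\sigma\dd B_t+\sigma_0\dd B^0_t,\\
\mu_t=\mathcal L^0(X^\xi_t),\qquad \nu_t=\mathcal L^0\big(X^\xi_t,U(t,X^\xi_t,\mu_t)\big),
\end{gathered}
\end{equation}
has strong solutions $X^\xi$ and $X^x$ starting from $\xi$ and $x$ at time $t_0$, and
\[
U(t,X^x_t,\mu_t)+\int_{t_0}^t\partial_x\widehat H\big(t',X^x_{t'},U(t',X^x_{t'},\mu_{t'}),\nu_{t'}\big)\dd t'
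\]
is a martingale.
\end{definition}

For Lipschitz $U$ this is the common characterization of weak and Lipschitz solutions in \cite[Sections 4 and 5.2]{LLMW}. In all our examples, $U$ does not depend on $x$, the flow \eqref{flow} is unique, and $\partial_x\widehat H$ vanishes along it. The integration by parts formulation \cite[Definition 4.1]{LLMW} and the Feynman--Kac formulation of \cite{BLL} then both say that $U(t,\mu_t)$ is a martingale. So the examples satisfy these formulations as well, apart from Lipschitz continuity.

A \emph{modulus} is a concave increasing function $\omega$ on $[0,\infty)$ with $\omega(0+)=\omega(0)=0$ and $\omega(r)\ge r$. It is \emph{Osgood} if $\int_0^1\dd r/\omega(r)=\infty$. We say that $U$ has modulus $\omega$ if
\[
|U(t,x,\mu)-U(t,x',\mu')|\le\omega\big(|x-x'|+\W_1(\mu,\mu')\big).
\]
The constants $c,C>0$ may change from line to line.

\subsection{A reduced system}
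Let $\T=\R/2\pi\mathbb Z$. We consider an unknown $u=(P,Q)\in\R^2$ depending on $s\in[s_-,s_+]$, $z\in\T^2$, $y\in\T$ and a parameter $r\in[0,1]$, and the system
\begin{equation}\label{red}
\partial_su=\Delta_zu+b\,\partial_yu+f,\qquad u(s_-)=u_0(y,r).
\end{equation}
The coefficients $b\in\R$ and $f\in\R^2$ are continuous functions of $(s,z,y,r,u)$. There is no diffusion in $y$. With $W$ a Brownian motion, the characteristic from $(s,z,y)$ runs backward in $s$:
\[
Z_\tau=z+\sqrt2\,W_\tau,\qquad \dot Y_\tau=b\big(s-\tau,Z_\tau,Y_\tau,r,u(s-\tau,Z_\tau,Y_\tau,r)\big),\quad Y_0=y.
\]
We call a continuous $u$ with $u(s_-)=u_0$ a \emph{solution} if, from each starting point, this ODE has a unique solution for almost every path, and $u(s-\tau,Z_\tau,Y_\tau,r)+\int_0^\tau f$ is a martingale. We shall always arrange that
\begin{equation}\label{norm}
\text{for }r\le1/3:\qquad u=0,\quad f|_{u=0}=0,\quad b\text{ and }f\text{ do not depend on }y.
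\end{equation}

\begin{lemma}\label{lem:couple}
Suppose that the drift of the characteristics is bounded. Let $\varphi(s,z,y)$ be bounded, independent of $z$ at $s=s_-$, and a martingale along characteristics. If $\varphi$ has modulus $\omega$ in $y$, then it has modulus $C\omega$ in $z$, and $|\varphi(s,\cdot)-\varphi(s',\cdot)|\le C\omega(\sqrt{|s-s'|})$.
\end{lemma}
\begin{proof}
Couple the paths from $z$ and $z'$ by reflection. Let $\tau$ be the minimum of their meeting time and $s-s_-$. Then $\E\tau\le C|z-z'|$, and at time $\tau$ the $y$-components differ by at most $C\tau$. Jensen's inequality gives the first claim. The second follows from the martingale property between $s$ and $s'$.
\end{proof}

\subsection{Lifting to the master equation}
Fix $\sigma_0>0$. Put $\kappa=(s_+-s_-)/T$, $s(t)=s_-+\kappa(T-t)$, $\bar x=\int x\dd\mu$, and $z(\mu)=\sqrt{2\kappa}\,\sigma_0^{-1}(\bar x_1,\bar x_2)$. The variables $y$ and $r$ will describe the shape of $\mu$, which the common noise does not affect.

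\begin{lemma}\label{lem:chart}
There are functionals $y(t,\mu)\in\T$ and $r(t,\mu)\in[0,1]$, smooth on $\{r>1/4\}$, and a function $v(t,x,\mu)$ with the following properties.
\begin{itemize}
\item[(i)] $v$ is bounded with all its derivatives. It depends only on $t$, $x_2$ and the law of $x_2$.
\item[(ii)] Let the first two coordinates of $X$ have drifts $\beta_tv(t,X_t,\mu_t)$ and $0$, where $\mu_t=\mathcal L^0(X_t)$ and $\beta$ is bounded and adapted to $B^0$. Then $z(\mu_t)$ is a Brownian motion with generator $\kappa\Delta$, and $r(t,\mu_t)$ is constant. If $r\ge1/3$, then $\dd y(t,\mu_t)=\beta_t\dd t$.
\item[(iii)] At $t=0$, every value of $(z,y)$ is attained by a measure with $r\ge3/4$.
\item[(iv)] The functional $r$ is $\W_1$-Lipschitz. On $\{r\ge1/4\}$, $y$ is $\W_1$-Lipschitz if $\sigma=0$, and $\W_2$-Lipschitz on bounded sets if $\sigma>0$.
\end{itemize}
\end{lemma}
\begin{proof}
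\textit{The case $\sigma=0$.} Take smooth $\phi_\pm:\R\to[0,1]$, supported within distance $1/2$ of $\pm1$, with $\phi_\pm(\pm1)=1$. Take $\gamma\in C_c^\infty(\R)$ equal to $\pm1/2$ on their supports. Set
\[
\zeta_\pm=\int e^{ix_1}\phi_\pm(x_2-\bar x_2)\dd\mu,\qquad re^{iy}=4\zeta_+\overline{\zeta_-},\qquad v=\gamma(x_2-\bar x_2)-\int\gamma(x_2'-\bar x_2)\dd\mu(x').
\]
The drift has mean zero, and $X_2-\bar x_2$ is constant in time. Hence $\zeta_\pm$ are multiplied by a common phase and by $\exp(\pm\frac i2\int\beta)$. This gives (ii). For (iii), take two atoms of equal mass with $x_2=\bar x_2\pm1$.

\textit{The case $\sigma>0$.} Choose $k>0$ with $k^2\sigma^2T\le1/8$, and let $\gamma(t,a)=e^{-k^2\sigma^2(T-t)/2}\sin(ka)$. Set
\[
g=\gamma(t,x_2-\bar x_2)-\int\gamma(t,x_2'-\bar x_2)\dd\mu(x'),\qquad y=\int x_1g\dd\mu,\qquad D=\int g^2\dd\mu .
\]
Let $r$ be the variance of $\sin\big(k(\xi_2-\bar x_2+\sigma\sqrt{T-t}\,\mathcal N)\big)$, where $\xi$ has law $\mu$ and $\mathcal N$ is an independent standard normal variable. Decomposing this variance conditionally on $\xi$ gives $0\le r-D\le1/8$. Put $v=\chi(r)g/D$, with $\chi$ smooth, $\chi=0$ for $r\le1/4$, and $\chi=1$ for $r\ge1/3$.

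The increments of $X_2-\bar x_2$ are those of $\sigma B_2$. Therefore $r$ is constant, and $g(t,X_t,\mu_t)$ is a centered martingale driven by $B_2$. It\^o's formula gives $\dd y=\beta_t\chi(r)\dd t$. For (iii), take two atoms of equal mass with $x_2=\bar x_2\pm\pi/(2k)$.

In both cases, (i) and (iv) can be read from the formulas.
\end{proof}

Let $u$ be a solution of \eqref{red} satisfying \eqref{norm}. We cut off $b$ and $f$ outside a neighborhood of the range of $u$. From now on in this subsection, $(s,z,y,r)$ stands for $(s(t),z(\mu),y(t,\mu),r(t,\mu))$. For a large constant $\Lambda$ we use two liftings.

\smallskip\noindent
\textbf{(a)} Suppose that $f=0$ and that $b$ is Lipschitz in $(z,y,r,u)$, uniformly in $s$. Take $x=(x_1,x_2,x')\in\R^4$ with $x'\in\R^2$, and split $p$ and $a$ in the same way. Let $\mu$ be the first marginal of $\rho$. Set
\[
H=-\tfrac12|p|^2+\kappa\Lambda\,v\,b\sin(p_1/\Lambda),\qquad G=\Lambda x'\cdot u_0,\qquad U=(0,0,\Lambda u),
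\]
where the last argument of $b$ is $-\Lambda^{-1}\int a'\dd\rho$.

\smallskip\noindent
\textbf{(b)} Suppose that $b$ and $f$ are smooth. Take $x=(x_1,x_2,x',x'')\in\R^6$ with $x',x''\in\R^2$. Set
\begin{gather*}
H=-\tfrac12|p|^2+\kappa\Lambda\Big[v\,b\sin(p_1/\Lambda)+\sum_{i=1}^2f_i\sin(p_i''/\Lambda)\Big],\\
G=\Lambda x'\cdot(u_0+\bar x''),\qquad U=\big(0,0,\Lambda(u+\bar x''),0\big),
\end{gather*}
where the last argument of $b$ and $f$ is $p'/\Lambda-\bar x''$. This game has no interaction through controls.

\smallskip
Higher dimensions are reached by adding coordinates that enter only through $-\frac12|p|^2$.

\begin{proposition}\label{prop:lift}
For $\Lambda$ large, the following hold in both cases.
\begin{itemize}
\item[(i)] We have $-\frac32I\le\partial_{pp}H\le-\frac12I$. If $\sigma=0$ and $u_0$ is Lipschitz, then Assumption \ref{ass} holds.
\item[(ii)] $U$ is a weak solution. Its flow \eqref{flow} is unique, and is a mean field equilibrium with value
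\[
V(t,x,\mu)=x\cdot U(t,\mu)-\frac12\E\int_t^T|U(t',\mu_{t'})|^2\dd t'.
\]
\item[(iii)] $V$ is continuous, and it is a classical solution of \eqref{master} if $u,b,f$ are smooth. If $(u_N,b_N,f_N)\to(u,b,f)$ uniformly, then $V_N\to V$ uniformly on bounded sets.
\end{itemize}
\end{proposition}
\begin{proof}
(i) The $p$-Hessian of $H+\frac12|p|^2$ is $O(1/\Lambda)$. In case (a) we have $\partial_{p'}H=-p'$. So the fixed-point equation forces the last argument of $b$ to be $\Lambda^{-1}\int p'\dd\nu$, and it determines $\rho$ explicitly. The Lipschitz bounds follow from Lemma \ref{lem:chart}.

(ii) At $p=U$ we have $\partial_xH=0$ and $H=-\frac12|U|^2$. The drifts of $x_1$, $x_2$, $x'$ and $x''$ are $\kappa bv$, $0$, $-U'$ and $\kappa f$. By Lemma \ref{lem:chart}, when $r\ge1/3$ the pair $(z,y)$ follows the characteristic of \eqref{red} with $\tau=\kappa(t-t_0)$. When $r<1/3$, the drifts do not involve $y$, by \eqref{norm}. In either case $X$ is then obtained by integration, which gives existence and uniqueness. Since $u+\kappa\int f\dd t$ and $\bar x''-\kappa\int f\dd t$ are martingales, so is $U_t:=U(t,\mu_t)$.

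Now let $X$ start at $x$ and use an arbitrary square integrable control $\alpha$. Only the $x'$-components of $U_t$ are nonzero, and they do not depend on the $x'$-components of the noises. Thus $\E G(X_T,\mu_T)=\E[X_T\cdot U_T]=x\cdot U_{t_0}+\E\int\alpha_t\cdot U_t\dd t$. Moreover $\alpha_t\cdot U_t+L\ge-\frac12|U_t|^2$, with equality for $\alpha=\partial_pH$. This proves optimality and the formula for $V$.

(iii) The integral term in $V$ is a function of $(t,z,y,r,\bar x'')$. For an ODE with bounded continuous right side, uniqueness implies continuous dependence on the initial point and on the right side. Applying this path by path, and then dominated convergence, gives continuity and convergence. If $u,b,f$ are smooth, the Feynman--Kac formula shows that the integral term is smooth. For fixed $x$, the process $V(t,x,\mu_t)$ has drift $\frac12|U_t|^2=-H$. Also $\partial_{xx}V=0$, and $\tr\partial_{x\mu}V=0$ because $U$ does not depend on the law of $x'$. It\^o's formula therefore gives \eqref{master}.
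\end{proof}

In case (a), $\partial_pH$ depends on the control marginal of $\rho$ with Lipschitz constant $O(1/\Lambda)$. Hence, for $\sigma=0$ and Lipschitz $u_0$, the Legendre transform $L$ and $G$ also satisfy \cite[Assumptions 2.4--2.6]{LLMW}, uniformly in $t$.

\section{Uniqueness under Osgood's condition}
A direct Gronwall argument would follow the separation of two flows up to time $T$, and this loses too much. We instead stop the flows early and use the modulus of $U$ at the stopping time.

\begin{theorem}\label{thm:osgood}
Let $\sigma,\sigma_0\ge0$, and let Assumption \ref{ass} hold. If a weak solution $U$ has an Osgood modulus $\omega$, then every weak solution $U'$ coincides with $U$.
\end{theorem}
\begin{proof}
Put $N(x,\mu)=1+|x|+M_1(\mu)$, and let $\delta(t)$ be the supremum of $|U-U'|/N$ over times in $[t,T]$. It is finite, and $\delta(T)=0$. We claim that there is $c>0$ such that, for all $\eta>0$,
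\begin{equation}\label{claim}
\delta(t_1)\le\eta\quad\Longrightarrow\quad\delta\big((t_1-h)^+\big)\le4\eta,\qquad h:=c\,\omega^{-1}(\eta/4)/\eta .
\end{equation}

Let $\bar\delta=\max\{\eta,\delta((t_1-h)^+)\}$. Start the flows of $U$ and $U'$ from the same $(x,\xi)$ at a time $t_0\in[(t_1-h)^+,t_1]$, and write $N=N(x,\mathcal L(\xi))$. Since $h\le c$ and the drifts grow linearly, for small $c$ we have on $[t_0,t_1]$
\[
\E N(X'^x_t,\mu'_t)\le2N,\qquad \E N(X'^\xi_t,\mu'_t)\le4N.
\]
Put $D(t)=N^{-1}\E[|X_t^\xi-X_t'^\xi|+|X_t^x-X_t'^x|]$. Jensen's inequality and $\omega(Na)\le N\omega(a)$ give
\[
\E|U(t,X^x_t,\mu_t)-U(t,X'^x_t,\mu'_t)|\le N\omega(D(t)).
\]
The same holds for $X^\xi$, with an extra factor $2$. Therefore the values of $\partial_p\widehat H$ and $\partial_x\widehat H$ along the two flows differ in $\mathbb L^1$ by at most $CN(\omega(D)+\bar\delta)$. In particular $D(t)\le C\int_{t_0}^t(\omega(D)+\bar\delta)$.

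Let $a=\omega^{-1}(\bar\delta/4)$. Convexity of $\omega^{-1}$ gives $h\le ca/\bar\delta$. As long as $D\le a$, we have $D\le2Ch\bar\delta\le2Cc\,a$. So for small $c$, the bound $D\le a$ holds on all of $[t_0,t_1]$. The two martingale properties now yield
\[
N^{-1}|U-U'|(t_0,x,\mathcal L(\xi))\le\omega(D(t_1))+2\eta+2Ch\bar\delta\le2\eta+\bar\delta/2 .
\]
Taking the supremum proves \eqref{claim}.

Let $r_k=\omega^{-1}(4^{-k})$. Since $\int_{r_{k+1}}^{r_k}\dd r/\omega\le4^{k+1}r_k$, the steps $h_k=c4^kr_{k+1}$ have infinite sum. Given $j$, choose $J$ with $\sum_{k=j+1}^Jh_k\ge T$. Applying \eqref{claim} with $\eta=4^{-J},\dots,4^{-j-1}$ gives $\delta(0)\le4^{-j}$. Hence $U=U'$.
\end{proof}

\section{Necessity of Osgood's condition}
\begin{theorem}\label{thm:lip}
Let $\omega$ be a modulus which is not Osgood. Let $\sigma=0$, $\sigma_0>0$, $T>0$ and $d\ge4$. There are data satisfying Assumption \ref{ass}, with $H$ uniformly concave in $p$, for which \eqref{master} has two weak solutions of modulus $C\omega$ that differ at $t=0$.
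\end{theorem}
\begin{proof}
We construct two solutions of \eqref{red} with $f=0$ and apply lifting (a). Until Step 4 we take $y\in\R$ and ignore $r$. We write $z$ for $z_1$; nothing depends on $z_2$.

Replacing $\omega$ by $\min\{\omega,r+\sqrt r\}$, which is again not Osgood, we may assume $\omega(r)\le2\sqrt r$ on $[0,1]$. For $n\ge0$ put
\[
a_n=2^{-n},\qquad \ell_n=\omega^{-1}(a_n),\qquad t_n=\ell_n/a_n,\qquad \xi_n=\lceil t_n^{-1/2}\rceil .
\]
Then $2^{-n-2}\le t_n\le1$. Since $\ell_{n+1}\le\ell_n/2$, we have $t_n\le2\int_{\ell_{n+1}}^{\ell_n}\dd r/\omega$. Hence $\sum t_n<\infty$.

\smallskip\noindent\textbf{Step 1. Two monotone functions $P^0,P^1$.}
Let $\mathcal Y_\infty$ be the odd piecewise linear function with nodes $\mathcal Y_\infty(a_n)=\ell_n$ and slope $2$ on $[1,\infty)$. Let $\mathcal Y_n(P)=t_nP$ for $|P|\le a_n$, and $\mathcal Y_n=\mathcal Y_\infty$ elsewhere. These functions are convex on $[0,\infty)$ and lie above $\mathcal Y_\infty$ there. Their inverses, and the inverses of their convex combinations, thus have modulus $C\omega$. We use two kinds of phases.

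A \emph{change} from $\mathcal Y$ to $\mathcal Y'$ of duration $t$ sets $P(s,\cdot)=((1-\chi(s))\mathcal Y+\chi(s)\mathcal Y')^{-1}$. Here $\chi$ increases from $0$ to $1$, and $\chi'\le2/t$ is smooth and compactly supported in the phase. Then $P$ is constant along the characteristics of the drift $-\chi'(s)(\mathcal Y'-\mathcal Y)(P)$.

For the second kind, fix $\psi_0,\psi_1\in C_c^\infty((-1,1))$ with $0\le\psi_i\le1/100$ and $|\psi_i'|\le1/2$. We require that $\psi_1>0$ on $[-\frac34,\frac34]$, that $\psi_0=0$ near $0$, and that $\psi_0=\psi_1$ outside $[-\frac18,\frac18]$. For a large constant $\Sigma$, fix $\eta\in C_c^\infty((0,\Sigma);[0,1])$ equal to $1$ on $[1,\Sigma-1]$.

The $n$-th \emph{stirring} has duration $\Sigma/\xi_n^2$. Let $\tau$ be $\xi_n^2$ times the time elapsed in this phase, and let $\hat z=\xi_nz$, $\hat y=y/\ell_n$. For $i=0,1$ set
\[
P^i=a_n\big(\hat y+\eta(\tau)\cos(\hat z)\,\psi_i(\hat y)\big)\quad\text{for }|y|\le\ell_n,\qquad P^i=\mathcal Y_n^{-1}(y)\quad\text{elsewhere}.
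\]
This solves $\partial_sP^i=\partial_z^2P^i+b^i\partial_yP^i$ with
\begin{equation}\label{stir}
b^i=\ell_n\xi_n^2\,\frac{(\eta'+\eta)(\tau)\cos(\hat z)\,\psi_i(\hat y)}{1+\eta(\tau)\cos(\hat z)\,\psi_i'(\hat y)} .
\end{equation}
Since $P^i$ is increasing in $y$, we may regard $b^i$ as a function of $(s,z,P)$. It equals $\ell_n\xi_n^2\le4a_n$ times a fixed smooth function of $(\tau,\hat z,P/a_n)$. As $a_n\xi_n\le C$, it is Lipschitz in $(z,P)$ uniformly in $n$. Moreover $b^0=b^1$ for $|P|\ge a_n/7$.

On $[s_-,0]=[-1,0]$ we perform a change from $\mathcal Y_0$ to $\mathcal Y_\infty$. For $s>0$ we perform blocks $\dots,n+1,n,\dots,0$ in this order, accumulating at $s=0$ and ending at $s_+<\infty$. Block $n$ is a change from $\mathcal Y_{n+1}$ to $\mathcal Y_n$ of duration $t_n$, followed by the $n$-th stirring. The function $\mathcal Y_n-\mathcal Y_{n+1}$ is $2t_n$-Lipschitz and vanishes for $|P|\ge a_n$.

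We obtain $P^0,P^1$ with modulus $C\omega$ in $y$. Their drifts $b^i(s,z,P)$ are continuous, uniformly Lipschitz in $(z,P)$, and zero for $|P|\ge1$. Characteristics are unique: the drift is locally Lipschitz in $y$ for $s\ne0$, and $P^i$ is constant along any characteristic in $s\le0$. Along its own characteristics, $P^i$ is a martingale.

\smallskip\noindent\textbf{Step 2. The second component.}
Let $P^i_{\rm end}$ be the value of this martingale at $s_-$, and put $Q^i(s,z,y)=\E|P^i_{\rm end}|$. By the Markov property, $Q^i$ is a martingale too. The flow preserves order in $y$, so $|Q^i(y)-Q^i(y')|\le|P^i(y)-P^i(y')|$. By Lemma \ref{lem:couple}, $u^i=(P^i,Q^i)$ is continuous and has modulus $C\omega$ in $(z,y)$.

For $i=0$ the point $y=0$ is fixed by the flow, and $P^0$ has the sign of $y$. Hence $Q^0=|P^0|$. For $i=1$ we claim that there is $c_*>0$ such that, during the $n$-th stirring,
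\begin{equation}\label{signal}
Q^1-|P^1|\ge c_*a_n\qquad\text{whenever }|P^1|\le a_n/7 .
\end{equation}
In rescaled variables, the motion \eqref{stir} does not depend on $n$. The starting point satisfies $|\hat y|\le1/6$. With probability at least $c$, the integral of $|\cos\hat Z|$ over the rest of the stirring is so small that the characteristic leaves it with $|\hat y|\le1/4$. The next phase it meets is a change, which preserves $P^1$. So it enters the $(n+1)$-th stirring with $|\hat y|\le1/2$ in the new units.

Fix a sign. With probability at least $c$, outside a short set of times, $\cos\hat Z$ stays near $\pm1$ while $\tau\in[1,\Sigma-1]$ and near $0$ otherwise. If $\Sigma$ is large, the characteristic then exits with $\pm\hat y\ge1/2$. By Jensen's inequality, $\E(P^1_{\rm end})^\pm\ge ca_n$. Since $Q^1-|P^1|=2\min_\pm\E(P^1_{\rm end})^\pm$, this proves \eqref{signal}.

\smallskip\noindent\textbf{Step 3. A single equation.}
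During the $n$-th stirring define
\[
b(s,z,P,Q)=b^0+\min\Big\{1,\frac{(Q-|P|)^+}{c_*a_n}\Big\}(b^1-b^0),
\]
and let $b=b^0=b^1$ at all other times. Since $|b^i|\le Ca_n$, the function $b$ is continuous and uniformly Lipschitz in $(z,P,Q)$. It equals $b^0$ on the graph of $u^0$ and, by \eqref{signal}, it equals $b^1$ on the graph of $u^1$. So $u^0$ and $u^1$ solve the same system with the same Lipschitz initial value. By \eqref{signal}, they differ at $s_+$.

\smallskip\noindent\textbf{Step 4. Localization.}
Nothing moves in $|y|\ge1$. Take $\zeta\in C_c^\infty((-3,3))$ equal to $1$ on $[-2,2]$. We may multiply $u^i$ by $\zeta(y)$ and $b$ by $\zeta(2y)$. Let $\lambda(r)\in[0,1]$ be smooth, equal to $0$ for $r\le1/3$ and to $1$ for $r\ge1/2$. Replace $u^i$ and $b$ by
\[
\lambda u^i(s,z,y/\lambda),\qquad \lambda b(s,z,y/\lambda,u/\lambda),
\]
understood as $0$ when $\lambda=0$, and extend them periodically in $y$. The system is invariant under this scaling.

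The new $b$ and $u_0$ are Lipschitz in $\lambda$, because the old ones have bounded gradients in $(y,u)$ with bounded support. The inequality $\lambda\omega(a/\lambda)\le\omega(a)$ and the compact support in $y$ show that the new $u^i$ have modulus $C\omega$ in $(z,y,\lambda)$. Condition \eqref{norm} holds. Proposition \ref{prop:lift} and Lemma \ref{lem:chart}(iii)--(iv) complete the proof.
\end{proof}

\section{Non-uniqueness for smooth data}
The drift in Section 4 depends on $u$ at arbitrarily small scales, so it is not smooth. We now use
\begin{equation}\label{coef}
b=b_0(s,z_1)+b_1(s,z_1)P+b_2(s,z_2)Q,\qquad f=\big(0,(\partial_sR-\partial_{z_2}^2R)P\big),
\end{equation}
with smooth functions $b_0,b_1,b_2$ and $R(s,z_2)$. The function $b_1$ will vanish for $s\ge0$, and the others for $s\le1$.

\subsection{Loss of Lipschitz continuity}
Fix a smooth, odd, $2\pi$-periodic function $g$, concave on $[0,\pi]$, with $|g'|\le1$ and $g(y)=y$ for $|y|\le1$. Let $s_n=-\sum_{j\ge n}j^{-2}$ and $s_-=s_1$. In this subsection we write $z$ for $z_1$.

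\begin{proposition}\label{prop:blow}
There is a smooth $b_1\ge0$, vanishing for $s\ge0$ and near each $s_n$, with the following properties. For $\lambda\in[0,1]$, the problem
\begin{equation}\label{burgers}
\partial_sP=\partial_z^2P+b_1P\,\partial_yP,\qquad P(s_1)=\lambda g,
\end{equation}
has a solution on $[s_1,1]$ which is smooth for $s<0$ and satisfies $|P|\le2$. Moreover:
\begin{itemize}
\item[(i)] For every $\alpha<1$, $P$ is $\alpha$-H\"older in $(z,y,\lambda)$, uniformly in $s$.
\item[(ii)] For $\lambda=1$ there is an odd, locally absolutely continuous function $F$ such that
\[
cF'(y)\le\partial_yP(1,z,y)+2\le CF'(y).
\]
Its derivative $F'\ge1$ is periodic and nonincreasing on $(0,\pi)$. For small $\ell>0$,
\begin{equation}\label{rough}
F(\ell)/\ell\ge c\exp\big(c(\log\log\ell^{-1})^2\big).
\end{equation}
\end{itemize}
\end{proposition}
\begin{proof}
\textbf{Step 1. The coefficient.} Let $h_n=e^{-\sqrt n}$, and let $\varphi\in C_c^\infty((0,1)\times(-1,1))$ be nonnegative with integral $1$. Let $k_n(\tau,\xi)$ vanish for $\tau\le0$ and solve
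\[
\partial_\tau k_n-\partial_\xi^2k_n=h_n^{-3}\varphi(\tau/h_n^2,\xi/h_n)\qquad\text{on }\R\times\T .
\]
Duhamel's formula bounds the derivatives of $k_n$ of order $m$ by $C_mh_n^{-1-2m}$. It also gives $c\le k_n\le C$ for $\tau\ge1$. For $s<0$ define
\[
A(s,z)=1+\sum_n2^nk_n\big(n^2(s-s_n),nz\big),\qquad \Gamma=\frac{\partial_sA-\partial_z^2A}{A}\ge0,\qquad b_1=\frac\Gamma A .
\]
On $I_n=[s_n,s_{n+1}]$ we have $c2^n\le A\le C2^n/h_n$, and $A(s_n)\le C2^n$. It follows that
\begin{equation}\label{sizes}
\|b_1\|_{C^m(I_n\times\T)}\le C_m2^{-n}(n/h_n)^{C_m},\qquad\int_{I_n}\|\Gamma\|_\infty\le\frac C{h_n},\qquad\int_{I_n}\|b_1\|_\infty\le\frac{C2^{-n}}{h_n}.
\end{equation}
Hence $b_1$ extends smoothly by zero to $s\ge0$.

Let a path $Z$ start anywhere at time $s_{n+1}$. Then
\begin{equation}\label{hit}
\mathbb P(Z\text{ meets the support of }\Gamma\text{ during }I_n)\le Ch_n .
\end{equation}
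Indeed, in rescaled variables it first runs for a time $1-h_n^2\ge3/4$, after which its density on $\T$ is bounded. It must then visit $[-h_n,h_n]$ within a time $h_n^2$, during which its expected range is $O(h_n)$.

\smallskip\noindent\textbf{Step 2. Existence and concavity for $s<0$.}
The maximum principle gives $|P|\le2$. We have
\[
\partial_sP_y=\partial_z^2P_y+b_1P\,\partial_yP_y+b_1P_y^2,\qquad \partial_sA=\partial_z^2A+b_1A^2,
\]
so comparison gives $-1\le P_y\le A$. The equations for higher derivatives are then linear with controlled coefficients, and the smooth solution exists for all $s<0$. It is odd in $y$, so $[0,\pi]$ is invariant under the characteristics. Differentiating again and using the Feynman--Kac formula,
\begin{equation}\label{second}
P_{yy}=\lambda\,\E\Big[g''(Y_{\rm end})\exp\Big(3\int b_1P_y\Big)\Big].
\end{equation}
Thus $P$ is concave and nonnegative on $[0,\pi]$.

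\smallskip\noindent\textbf{Step 3. H\"older estimates.}
Let $Y<Y'$ be characteristics driven by the same path. Since $b_1P_y\le\Gamma$, their distance grows at most by the factor $e^{\mathcal I}$, where $\mathcal I=\sum_j\mathcal I_j$ and $\mathcal I_j$ is the integral of $\Gamma$ along the path during $I_j$. Hence the $\alpha$-H\"older constant of $P(s,z,\cdot)$ is at most $C\,\E e^{\alpha\mathcal I}$.

The Feynman--Kac formula for $A$ shows that $\E e^{\mathcal I_j}\le C$ for paths starting at $s_{j+1}$, and $\E e^{\mathcal I_j}\le C/h_j$ for paths starting inside $I_j$. In the first case, H\"older's inequality and \eqref{hit} give
\[
\E e^{\alpha\mathcal I_j}\le1+Ch_j^{1-\alpha}.
\]
As $\sum h_j^{1-\alpha}<\infty$, the Markov property bounds the H\"older constant by $C_\alpha$ at the times $s_n$, and by $C_\alpha/h_n$ on $I_n$.

To remove the last factor, note that characteristics move by at most $d_n=C2^{-n}/h_n$ during $I_n$. If $|y-y'|\ge d_n$, the bound at $s_n$ gives
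\[
|P(y)-P(y')|\le C_\alpha(|y-y'|+2d_n)^\alpha\le C_\alpha|y-y'|^\alpha .
\]
If $|y-y'|\le d_n$, use the exponent $\alpha'=(1+\alpha)/2$ and the bound $h_n^{-1}d_n^{\alpha'-\alpha}\le C_\alpha$. This proves the estimate in $y$. Lemma \ref{lem:couple} gives the estimate in $z$ and uniform continuity in $s$.

For $\lambda$, let $\mathcal D=\partial_s-\partial_z^2-b_1P\partial_y-b_1P_y$. Then $\mathcal DP_\lambda=0$ and $\mathcal D(P_y+2)\ge-2b_1(P_y+2)$. Comparison yields $|P_\lambda|\le C(P_y+2)$. So the value of $P+2y$ at $(y,\lambda')$ lies between its values at $(y\pm C|\lambda-\lambda'|,\lambda)$. This gives the estimate in $\lambda$.

Thus $P$ extends continuously to $s=0$. We continue it by the heat equation in $z$, which preserves (i). By \eqref{hit} and the Borel--Cantelli lemma, almost every path meets the support of $b_1$ in only finitely many $I_n$. Characteristics are therefore unique across $s=0$, and the martingale property extends by continuity.

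\smallskip\noindent\textbf{Step 4. The lower bound.}
Let $\lambda=1$, and let $F(y)$ be the $z$-average of $P(0,z,y)+2y$. Step 2 and the two-sided bound on the heat kernel of $\T$ at time $1$ give all the claims in (ii) except \eqref{rough}.

Put $y_n=\exp(-Cn/h_n)$. By \eqref{sizes}, characteristics starting at time $s_n$ in $[-y_n,y_n]$ remain in $[-1,1]$. So $P(s_n,z,\cdot)$ is linear on $[-y_n,y_n]$, by \eqref{second}. Its slope is $A$, because $P_y(s,z,0)$ and $A$ solve the same Cauchy problem. For large $n$, \eqref{hit} shows that a characteristic starting at $s=0$ does not move before reaching $s_n$ with probability at least $1/2$. Since $P\ge0$ on $[0,\pi]$, we obtain $F(y_n)\ge c2^ny_n$. Finally, $F(\ell)/\ell$ is nonincreasing and $\log\log y_n^{-1}\le2\sqrt n$ for large $n$. This proves \eqref{rough}.
\end{proof}

\subsection{Amplification at one scale}
Fix $\eta\in C_c^\infty((0,1);[0,1])$ equal to $1$ on $[\frac14,\frac34]$, and put $\eta_0(\tau)=\eta(\tau)-\eta(2-\tau)$. Let $\mathcal S$ be the solution operator on $\R^3$, from $\tau=0$ to $\tau=2$, of
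\[
\partial_\tau\varphi=\Delta_z\varphi+\eta_0(\tau)\sin(z_1)\,\partial_y\varphi .
\]
It preserves positivity, constants and integrals, and it spreads supports in $y$ by at most $2$.

\begin{lemma}\label{lem:mix}
For every $k$ we have $\|\mathcal S\varphi\|_{C^k}\le C_k\sup_a\int_{|a'-a|\le1}|\varphi(a')|\dd a'$. There is $c_0\in(0,1)$ such that the kernel of $\mathcal S$ satisfies $\mathsf k(a,a')\ge c_0$ whenever $|a-a'|\le c_0$.
\end{lemma}
\begin{proof}
The uniformly local $L^1$ norm grows at most by a constant factor, because the transition probabilities have Gaussian tails. For $\tau\in(\frac14,\frac34)$, the vector fields $\partial_{z_1},\partial_{z_2},\sin(z_1)\partial_y-\partial_\tau$ and their brackets span the tangent space. By H\"ormander's theorem \cite{Hor}, all distributional solutions are smooth there. The closed graph theorem then bounds their interior $C^k$ norms by their local $L^1$ norms. The constants are uniform by periodicity and translation invariance. This gives the estimate at $\tau=1/2$, and the maximum principle for the differentiated equations propagates it to $\tau=2$.

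Let $\mathcal S_1$ be the operator from $0$ to $1$. Since $\eta_0(2-\tau)=-\eta_0(\tau)$, we have $\mathcal S=\mathcal S_1^*\mathcal S_1$. Hence $\mathsf k(a',a')=\|\mathcal S_1\delta_{a'}\|_{L^2}^2\ge c$, because $\mathcal S_1\delta_{a'}$ is a probability density with half of its mass in a ball of fixed radius. By the first part, $\mathsf k(\cdot,a')$ is uniformly Lipschitz. The lower bound follows.
\end{proof}

Put
\[
\delta=c_0/4,\qquad \varepsilon=\delta/8,\qquad \ell_n=\varepsilon^n,\qquad L_n=F(\ell_n)/\ell_n,\qquad \gamma_n=(n/L_n)^{1/2}.
\]
By \eqref{rough}, $\gamma_n$ tends to zero faster than every power of $1/n$. Also $L_{n+1}\le L_n/\varepsilon$, so $\gamma_n\le C\gamma_{n+1}$.

Let $S_n=1+\sum_{j\ge n}j^{-2}$ and $J_n=[S_{n+1},S_n]$. On $J_n$ we use the variables $\tau=n^4(s-S_{n+1})\in[0,n^2]$, $\hat z=n^2z$ and $\hat y=y/\ell_n$. For large $n$ we set there
\[
b_0=n^4\ell_n\eta_0(\tau)\sin\hat z_1,\qquad b_2=n^4\gamma_n\eta(\tau-2)\cos\hat z_2,\qquad R=\gamma_n\eta(\tau-3)\cos\hat z_2 .
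\]
Extended by zero to $s\le1$, these functions are smooth. On $\tau\in[0,2]$ the system acts by $\mathcal S$ in the rescaled variables, and on $\tau\ge4$ it is the heat equation.

Continue $P$ from Proposition \ref{prop:blow} to $s>1$ by the linear equation $\partial_sP=\Delta_zP+b_0\partial_yP$, and call the result $\bar P$. It does not depend on $z_2$. It retains property (i): in $(y,\lambda)$ by the maximum principle, and in $z$ by Lemma \ref{lem:couple}. The time supports of $b_0,b_1,b_2,R$ do not overlap. Therefore
\[
\bar u=(\bar P,R\bar P)
\]
solves \eqref{red}, \eqref{coef} with $u_0=(\lambda g,0)$.

Take $\lambda=1$. For $s>1$, the function $\bar u+w$ is another solution precisely when $w=(w_1,w_2)$ solves
\begin{equation}\label{pert}
\partial_sw=\Delta_zw+b_0\partial_yw+b_2w_2\big(\partial_yw+(\bar P_y,0)\big)+\big(0,(\partial_sR-\partial_{z_2}^2R)w_1\big).
\end{equation}
Let $\Psi_n$ be the solution map of \eqref{pert} across $J_n$. Let $T_n$ be the corresponding linear map, obtained by deleting $b_2w_2\partial_yw$. With $\|\cdot\|$ the norm of $L^1(\T^3)$, put $\|w\|_n=\gamma_n\|w_1\|+\|w_2\|$. Let $\mathcal C_n$ be the cone of nonnegative integrable functions $\phi(z_1,y)$ supported in $|y|\le\delta\ell_{n-1}$. Finally, let $\Pi_n\phi$ be the $z_2$-average of the second component of $T_n(0,\phi)$.

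\begin{proposition}\label{prop:step}
There are constants $c,C,D,D_k$ such that the following hold for all large $n$.
\begin{itemize}
\item[(i)] $\|T_nw\|_n\le Cn\|w\|_{n+1}$. For $\tau\ge2$, the linear solution has $C^k$ norm at most $D_k^n\|w\|_{n+1}$.
\item[(ii)] If $\phi\in\mathcal C_{n+1}$, then $\Pi_n\phi\in\mathcal C_n$, and
\[
cn\|\phi\|\le\|\Pi_n\phi\|\le Cn\|\phi\|,\qquad\|T_n(0,\phi)-(0,\Pi_n\phi)\|_n\le Cne^{-n^2}\|\phi\| .
\]
\item[(iii)] $\Psi_n$ is defined for $\|w\|_{n+1}\le D^{-n}$. On this ball, $\mathcal N_n=\Psi_n-T_n$ satisfies $\mathcal N_n(0)=0$ and
\[
\|\mathcal N_n(w)-\mathcal N_n(w')\|_n\le D^n(\|w\|_{n+1}+\|w'\|_{n+1})\|w-w'\|_{n+1}.
\]
For $\tau\ge2$, the two solutions differ in $C^1(\T^3)$ by at most $D^n\|w-w'\|_{n+1}$.
\end{itemize}
\end{proposition}
\begin{proof}
\textbf{Step 1. The background.} We claim that, for $\tau\ge2$,
\begin{equation}\label{back}
\begin{gathered}
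\|\bar P\|_{C^k}\le D_k^n,\qquad|\bar P_y|\le CL_n,\\
\bar P_y\ge0\ \text{ on }|y|\le3\ell_n,\qquad\bar P_y\ge cL_n\ \text{ on }|y|\le2\delta\ell_n .
\end{gathered}
\end{equation}
The first bound is Lemma \ref{lem:mix}. At $\tau=0$, the function $\bar P_y+2\ge0$ is an average of $P_y(1,\cdot)+2$ over points shifted in $y$ by at most $2\sum_{j>n}\ell_j\le\delta\ell_n/2$. Fix $z$ and apply Proposition \ref{prop:blow}(ii). The integral of $\bar P_y+2$ over any interval of length $2\ell_n$ is at most $C\ell_nL_n$. Its integral over $[-\delta\ell_n,\delta\ell_n]$ is at least $cF(\delta\ell_n/2)\ge c\ell_nL_n$.

The two parts of Lemma \ref{lem:mix} now give the second and fourth bounds at $\tau=2$, since $L_n\to\infty$. The third holds because $F'(y)\to\infty$ as $y\to0$. For $\tau\ge2$, $\bar P$ solves the heat equation in $z$, which preserves all four bounds.

\smallskip\noindent\textbf{Step 2. The linear map.}
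On $\tau\in[0,2]$ both components are contracted in $L^1$, and are smoothed as in Lemma \ref{lem:mix}. Afterwards
\begin{equation}\label{lin}
\begin{aligned}
\partial_\tau w_1&=\Delta_{\hat z}w_1+\gamma_n\eta(\tau-2)\cos(\hat z_2)\,\bar P_y\,w_2,\\
\partial_\tau w_2&=\Delta_{\hat z}w_2+\gamma_n(\eta'+\eta)(\tau-3)\cos(\hat z_2)\,w_1 .
\end{aligned}
\end{equation}
The two sources act one after the other. Duhamel's formula, \eqref{back} and $\gamma_n^2L_n=n$ give (i).

Now start from $(0,\phi)$ with $\phi\in\mathcal C_{n+1}$. On $\tau\in[2,3]$, $w_2$ is nonnegative, independent of $z_2$, and supported in $|y|\le3\ell_n\le\delta\ell_{n-1}$. By Lemma \ref{lem:mix}, it has mass at least $c\|\phi\|$ in $|y|\le2\delta\ell_n$. Hence $w_1=\pi\cos\hat z_2$, where
\[
\partial_\tau\pi=\partial_{\hat z_1}^2\pi-\pi+\gamma_n\eta(\tau-2)\bar P_yw_2 .
\]
By \eqref{back}, $\pi\ge0$ and $\|\pi(3)\|\ge c\gamma_nL_n\|\phi\|$.

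On $[3,4]$, apart from heat flow in $z_1$, the $z_2$-average of $w_2$ gains the term
\[
\frac{\gamma_n}2\int_0^1(\eta'+\eta)e^{-\tau}\dd\tau\;\pi(3)=\gamma_n\int_0^1\eta e^{-\tau}\dd\tau\;\pi(3).
\]
This term is nonnegative and has mass at least $cn\|\phi\|$. The rest of $w$ consists of the modes $\cos\hat z_2$ and $\cos2\hat z_2$. These decay at least by the factor $e^{-(n^2-4)}$ during $\tau\in[4,n^2]$. This proves (ii).

\smallskip\noindent\textbf{Step 3. The nonlinear map.}
The nonlinearity acts only for $\tau\in[2,3]$. At $\tau=2$, Lemma \ref{lem:mix} bounds the $C^2$ norm of $w$ by $D^n$ times its initial norm. On $[2,3]$ the second component solves
\[
\partial_\tau w_2=\Delta_{\hat z}w_2+\gamma_n\eta(\tau-2)\cos(\hat z_2)\,w_2\,\partial_yw_2 .
\]
After enlarging $D$, its datum is small in $C^2$. The maximum principle for its derivatives then gives a smooth solution whose $C^2$ norm in $(\hat z,y)$ grows at most by a constant factor. The equation for $w_1$ is linear, with a small drift and a source controlled by \eqref{back}.

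So the solution is bounded in $C^2$ by $D^n\|w\|_{n+1}$. The same argument for the difference of two solutions gives the $C^1$ bound. Finally, treating $b_2w_2\partial_yw$ as a source in \eqref{lin} gives the estimate for $\mathcal N_n$. We enlarge $D$ finitely many times in this argument.
\end{proof}

\subsection{A continuum of solutions}
\begin{theorem}\label{thm:smooth}
Let $\sigma\ge0$, $\sigma_0>0$, $T>0$ and $d\ge6$. There are smooth data $H(t,x,p,\mu)$ and $G(x,\mu)$ such that:
\begin{itemize}
\item $H+\frac12|p|^2$ is bounded with all its derivatives, and $\partial_{pp}H\le-\frac12I$;
\item $G$ is linear in $x$, and $\partial_xG$ is $\W_2$-Lipschitz on bounded sets. If $\sigma=0$, Assumption \ref{ass} holds.
\end{itemize}
For these data, \eqref{master} has weak solutions $U^\vartheta=\partial_xV^\vartheta$, $\vartheta\in[-1,1]$, pairwise distinct at $t=0$, with the following properties.
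\begin{itemize}
\item[(i)] For every $\alpha<1$, $U^\vartheta$ is $\alpha$-H\"older in $(x,\mu)$ on $\W_2$-bounded sets, uniformly in $t$. If $\sigma=0$, it has modulus $C_\alpha(r+r^\alpha)$.
\item[(ii)] From every $(t,\mu)$, the flow of $U^\vartheta$ is unique and is a mean field equilibrium with value $V^\vartheta$.
\item[(iii)] There are smooth, uniformly concave Hamiltonians $H_N^\vartheta$ converging to $H$ with all derivatives, uniformly on bounded sets, such that \eqref{master} with data $(H^\vartheta_N,G)$ has a classical solution $V^\vartheta_N$ on $[0,T]$. Moreover, $\partial_xV_N^\vartheta\to U^\vartheta$ uniformly, and $V_N^\vartheta\to V^\vartheta$ uniformly on bounded sets.
\end{itemize}
\end{theorem}
\begin{proof}
\textbf{Step 1. A linear mode emerging from $s=1$.}
Fix $n_0$ such that Proposition \ref{prop:step} applies, and $cn\ge1$, for $n\ge n_0$. For $N>n_0$, take a nonzero element of $\mathcal C_N$, apply $\Pi_{N-1},\dots,\Pi_{n_0}$, and normalize the final mass to $1$. At each fixed level $n$, the resulting functions are bounded in $C^1$ uniformly in $N>n$. A diagonal argument gives $\phi_n\in\mathcal C_n$ with $\phi_n=\Pi_n\phi_{n+1}$ and $\|\phi_{n_0}\|=1$.

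Put $m_n=\|\phi_n\|>0$, $\boldsymbol\phi_n=(0,\phi_n)$ and $\varrho_n=T_n\boldsymbol\phi_{n+1}-\boldsymbol\phi_n$. By Proposition \ref{prop:step}, for some $K\ge1$,
\begin{equation}\label{mass}
m_{n+1}\le m_n\le\frac{C^n}{n!},\qquad\|T_nw\|_n\le K\frac{m_n}{m_{n+1}}\|w\|_{n+1},\qquad\|\varrho_n\|_n\le Ce^{-n^2}m_n .
\end{equation}
The numbers
\[
\epsilon_n:=\sum_{j\ge n}K^j\big(Ce^{-j^2}+4D^jm_j\big)
\]
decay faster than any exponential. Choose $n_1\ge n_0$ with $\epsilon_{n_1}\le1/4$, and let $s_+=S_{n_1}$.

\smallskip\noindent\textbf{Step 2. The nonlinear correction.}
For $|\theta|\le1$ we seek $w_{(n)}=\theta\boldsymbol\phi_n+\zeta_n$ satisfying $w_{(n)}=\Psi_n(w_{(n+1)})$ for all $n\ge n_1$. It suffices to solve
\begin{equation}\label{fix}
\zeta_n=\sum_{j\ge n}T_n\cdots T_{j-1}\big[\theta\varrho_j+\mathcal N_j(\theta\boldsymbol\phi_{j+1}+\zeta_{j+1})\big].
\end{equation}
We work in the unit ball of the norm $\sup_n\|\zeta_n\|_n/m_n$. By \eqref{mass}, the product $T_n\cdots T_{j-1}$ has norm at most $K^{j-n}m_n/m_j$. Together with Proposition \ref{prop:step}(iii), this shows that the right side of \eqref{fix} is $\frac14$-Lipschitz in $\theta$ and in $\zeta$. It vanishes at $(0,0)$.

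The contraction principle gives a fixed point $\zeta(\theta)$ which is $\frac13$-Lipschitz in $\theta$, with $\zeta(0)=0$ and $\|\zeta_n\|_n\le2\epsilon_nm_n$. We obtain solutions $w^\theta$ of \eqref{pert} on $(1,s_+]$, with $w^0=0$, such that
\begin{equation}\label{family}
\begin{gathered}
\|w^\theta(s_+)-w^{\theta'}(s_+)\|_{n_1}\ge\tfrac23m_{n_1}|\theta-\theta'|,\\
\sup_{s\in J_n}\|w^\theta(s)-w^{\theta'}(s)\|_{C^1}\le C^nm_n|\theta-\theta'| .
\end{gathered}
\end{equation}
For $\tau\le2$, the second estimate is inherited from the end of $J_{n+1}$ through the linear equation. Since $C^nm_n\to0$, we may extend $w^\theta$ continuously by zero to $s\le1$. It is uniformly Lipschitz in $(z,y,\theta)$.

Take $\lambda(r)$ as in Section 4. Take a smooth $\chi(r)\in[0,1]$ equal to $0$ for $r\le2/3$ and to $1$ for $r\ge3/4$. Define
\[
u^\vartheta=\bar u\big|_{\lambda=\lambda(r)}+w^{\vartheta\chi(r)},\qquad u_0=(\lambda(r)g(y),0).
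\]
For $s>1$ the drift is $b_0+b_2w_2$, which is uniformly Lipschitz in $y$. So characteristics are unique, and the martingale property passes through $s=1$ by continuity. Thus all $u^\vartheta$ solve the same system \eqref{red}, \eqref{coef}, and they satisfy \eqref{norm}. They are $\alpha$-H\"older in $(z,y,r)$ for every $\alpha<1$.

We apply lifting (b). The coefficients \eqref{coef} do not depend on $(y,r)$, so $H$ has the stated bounds for every $\sigma$. Proposition \ref{prop:lift} and Lemma \ref{lem:chart}(iv) give (i) and (ii). The solutions are distinct at $t=0$ by \eqref{family} and Lemma \ref{lem:chart}(iii).

\smallskip\noindent\textbf{Step 3. Approximation by classical solutions.}
Fix $\vartheta$ and write $\theta=\vartheta\chi(r)$. For integers $N'>N>n_1$ we make two changes to the coefficients.

First, we replace $b_1$ by zero for $s\ge s_{N'}$. By \eqref{sizes}, this change tends to zero in $C^\infty$. The new background $\bar u'=(\bar P',R\bar P')$ is smooth in all variables on $[s_-,s_+]$. The omitted displacement of the characteristics is at most $\sum_{n\ge N'}d_n$, so $\bar P'\to\bar P$ uniformly as $N'\to\infty$. By Lemma \ref{lem:mix}, for $\lambda=1$ the convergence holds in every $C^k$ on $[S_N,s_+]$.

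Second, let $E_N(s,z_1,y)$ be the $z_2$-average of the second component of the linear solution on $J_N$ starting from $\boldsymbol\phi_{N+1}$. It solves the heat equation for $\tau\ge4$, and $E_N(S_N)=\phi_N$. Let $\chi_N(s)$ be a fixed smooth function of $\tau$, going from $0$ to $1$ within $(4,5)$. We add $(0,\theta\chi_N'E_N)$ to $f$. By Proposition \ref{prop:step}(i) and \eqref{mass}, the $C^k$ norm of this term is at most $C_k^Nm_N\to0$.

The modified system has the smooth solution $\bar u'$ up to time $S_{N+1}$, and $\bar u'+(0,\theta\chi_NE_N)$ on $J_N$. At $S_N$ the perturbation is $\theta\boldsymbol\phi_N$. It differs from $w^\theta(S_N)$ by at most $2\epsilon_Nm_N$ in $\|\cdot\|_N$.

Suppose first that this perturbation is evolved with the background $\bar P$. On the ball of radius $3m_{n+1}$, the map $\Psi_n$ has Lipschitz constant at most $2Km_n/m_{n+1}$. So for large $N$ the evolution exists up to $s_+$, and its distance from $w^\theta$ at each $S_n$ is at most $2(2K)^N\epsilon_Nm_n$. By Proposition \ref{prop:step}(iii) and \eqref{family}, the perturbation converges to $w^\theta$ uniformly on $[s_-,s_+]$ as $N\to\infty$.

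For fixed $N$, only finitely many intervals $J_n$ are involved. By continuous dependence on the coefficient $\bar P_y$, we may choose $N'$ so large that the evolution with background $\bar P'$ also exists and stays within $1/N$ of the previous one. It depends smoothly on $\theta$, hence on $r$.

We have found smooth solutions converging uniformly to $u^\vartheta$, with the same $u_0$ and with coefficients converging in $C^\infty$. Lifting them with the same $\Lambda$ and applying Proposition \ref{prop:lift}(iii) proves (iii).
\end{proof}

\begin{corollary}\label{cor}
Let $\sigma\ge0$, $\sigma_0>0$ and $d\ge6$. Consider any notion of solution for \eqref{master}, with smooth data and uniformly concave Hamiltonians, that has the following two properties:
\begin{itemize}
\item[(i)] classical solutions are solutions;
\item[(ii)] a limit of solutions is a solution whenever the data converge with all derivatives and $(V,\partial_xV)$ converge, uniformly on bounded sets.
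\end{itemize}
Then uniqueness fails for this notion, even among solutions whose gradient is H\"older continuous on bounded sets with every exponent below one.
\end{corollary}
\begin{proof}
By Theorem \ref{thm:smooth}(iii), every $V^\vartheta$ is a solution for the same data.
\end{proof}

\begin{remark}
The time dependence of $H$ is not essential for non-uniqueness with smooth data. Extend $H$ smoothly to $t\in\R$, add one coordinate $x_0$, and take the Hamiltonian $H(T-p_0,x,p,\mu)+x_0-\Lambda'p_0^2$. For large $\Lambda'$ it is uniformly concave. Each $U^\vartheta$, completed by the component $T-t$, is a weak solution for this autonomous Hamiltonian.
\end{remark}

\begin{remark}
Theorems \ref{thm:osgood} and \ref{thm:lip} give the exact threshold for Lipschitz data. For smooth data, Theorem \ref{thm:smooth} shows sharpness on the H\"older scale only; we do not decide whether every non-Osgood modulus can occur. Our Hamiltonians are non-separable, we have not optimized the dimension, and for $\sigma>0$ our $\partial_xG$ is Lipschitz only on bounded sets.
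\end{remark}

\end{document}
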